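\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{mainlemma}{Main Lemma}
\numberwithin{equation}{section}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
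\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A gap theorem for the Mabuchi energy]{Bergman Metrics, a Gap Theorem for the Mabuchi Energy, and Constant Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C55, 32Q26}
\keywords{Mabuchi energy, hyperdiscriminants, Chow forms, Bergman metrics, K-stability, constant scalar curvature}

\begin{abstract}
Let $X^n\subset\PP^N$ be a smooth variety of degree $d\geq 2$. By a theorem of Paul, the infimum of the Mabuchi energy over the Bergman metrics is computed by the Chow form and the hyperdiscriminant of $X$. We prove that if it lies within $d^{-C(n)}$ of the infimum over the whole K\"ahler class, then $X$ degenerates to a smooth manifold of constant scalar curvature. Conversely, such a degeneration makes the difference exponentially small in high degree. It follows that a polarized manifold has a constant scalar curvature K\"ahler metric if and only if it is K-polystable and the infima at levels $k$ and $k+1$ differ by $O(k^{-p(n)})$.
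\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Results}

Let $X^n\subset\PP^N$ be a smooth connected projective variety of degree $d\geq 2$, and let $\om$ be the restriction of the Fubini--Study form. Each $\sigma\in G=SL(N+1,\CC)$ gives a Bergman metric $\om+\ddb\vp_\sigma$ on $X$. For linearly normal $X$, Paul \cite{P12} showed that, up to a positive factor depending on $n$ and $d$, the Mabuchi energy $\nu_\om(\vp_\sigma)$ equals
\begin{equation}\label{paul}
\deg(R)\log\frac{\|\sigma\cdot\Delta\|^2}{\|\Delta\|^2}-\deg(\Delta)\log\frac{\|\sigma\cdot R\|^2}{\|R\|^2},
\end{equation}
where $R$ is the Chow form of $X$ and $\Delta$ is its hyperdiscriminant. Constant scalar curvature K\"ahler (cscK) metrics, on the other hand, minimize $\nu_\om$ over the space $\HH_\om$ of all K\"ahler potentials. This paper compares the two minimization problems through
\[
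\gap(X):=\inf_{\sigma\in G}\nu_\om(\vp_\sigma)-\inf_{\vp\in\HH_\om}\nu_\om(\vp),
\]
which we set equal to $+\infty$ if $\nu_\om$ is unbounded below.

For a polarized manifold $(X,L)$, fix a metric $h$ on $L$ with curvature $\om>0$. When $L^k$ is very ample put
\[
\nu_k:=\inf\Big\{\nu_\om\Big(\tfrac1k\log\sum_i|s_i|^2_{h^k}\Big)\ :\ \{s_i\}\text{ a basis of }H^0(X,L^k)\Big\},
\]
and let $\nu_\infty:=\inf_{\HH_\om}\nu_\om$. Up to normalization, $\nu_k$ is the infimum of \eqref{paul} for the $k$th embedding. Tian's density theorem \cite{T90} gives $\nu_k\to\nu_\infty$.

The Yau--Tian--Donaldson conjecture predicted that K-polystability implies the existence of a cscK metric. A counterexample has recently been announced by Liu; see \cite[\S3]{TZ}. We address the following two problems.

\medskip
\noindent\textbf{Problem 1.} \emph{How fast does $\nu_k$ converge, and what does the rate say about $X$?}

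\medskip
\noindent\textbf{Problem 2.} \emph{Which condition on the finite dimensional problems \eqref{paul} must be added to K-polystability in order to obtain a cscK metric?}
\medskip

By a \emph{smooth cscK degeneration} of $(X,L)$ we mean a test configuration $(\XX,\LL)\to\CC$ whose central fiber $X_0$ is smooth and has a cscK metric in $2\pi c_1(\LL|_{X_0})$. The trivial configuration is allowed, so every cscK manifold has one.

\begin{thmA}
There is a constant $C(n)$, depending only on $n$, with the following property. If $X^n\subset\PP^N$ is smooth of degree $d\geq2$ and
\[
\gap(X)<d^{-C(n)},
\]
then $(X,\mathcal O_X(1))$ has a smooth cscK degeneration.
\end{thmA}

No assumption is made on curvature, on automorphisms, or on the size of the almost minimizing $\sigma$. Theorem A has a strong converse, and the two together answer Problem 1 with a dichotomy.

\begin{thmB}
Let $(X,L)$ be a polarized manifold.
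\begin{enumerate}
\item If $(X,L)$ has a smooth cscK degeneration, then $\nu_\infty$ is finite and there is $c>0$ such that $\nu_k-\nu_\infty\leq e^{-ck}$ for all large $k$.
\item If it has none, then either $\nu_\infty=-\infty$, or
\[
\nu_k-\nu_\infty\geq k^{-n}\big(k^n\,(L^n)\big)^{-C(n)}
\]
for every $k\geq2$ such that $L^k$ is very ample.
\end{enumerate}
\end{thmB}

Set $p(n):=n(C(n)+1)+2$. The next result solves Problem 2.

\begin{thmC}
For a polarized manifold $(X,L)$ of dimension $n$ the following are equivalent.
\begin{enumerate}
\item The class $2\pi c_1(L)$ contains a cscK metric.
\item $(X,L)$ is K-polystable and $\nu_k$ converges exponentially fast to a finite limit.
\item $(X,L)$ is K-polystable, $\nu_k$ is finite for large $k$, and
\begin{equation}\label{rate}
\nu_{k+1}-\nu_k=O(k^{-p(n)}).
\end{equation}
\item $(X,L)$ is K-polystable and one embedding by a power of $L$ satisfies the hypothesis of Theorem A.
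\end{enumerate}
\end{thmC}

Theorem A rests on a statement that holds in every K\"ahler class. Call a Riemannian metric on a closed manifold \emph{$(\Lambda,\ell)$-bounded} if its volume is at most $\Lambda$, its injectivity radius is at least $\Lambda^{-1}$, and $|\nabla^j\Rm|\leq\Lambda$ for $0\le j\leq\ell$. We always take $\Lambda\geq2$.

\begin{thmD}
There is a constant $C'(n)$ with the following property. Let $(X^n,\om)$ be a compact K\"ahler manifold which is $(\Lambda,20n+42)$-bounded, and suppose that $\nu_\om\geq-\Lambda^{-C'(n)}$ on $\HH_\om$. Then there are K\"ahler metrics $\om_i\in[\om]$ such that $(X,J,\om_i)$ converges smoothly, modulo diffeomorphisms, to a compact cscK manifold.
\end{thmD}

By \cite[Theorem D]{P12}, properness of the Mabuchi energy along the one parameter subgroups of $G$ is equivalent to an inclusion between Chow and hyperdiscriminant polytopes. Theorem C therefore has a version stated in terms of the pairs $(R,\Delta)$.

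\begin{corollary}\label{polytope}
$(X,L)$ has a cscK metric and finite automorphism group if and only if, for all large $k$, the number $\nu_k$ is finite, the Mabuchi energy is proper along each one parameter subgroup of $SL(H^0(X,L^k))$, and \eqref{rate} holds.
\end{corollary}

Here the constants of properness may depend on $k$ and on the subgroup in any way.

\begin{corollary}\label{fano}
Let $X$ be a K-semistable Fano manifold and $L=-K_X$. The K-polystable degeneration of $X$ is smooth if and only if $\nu_k$ is finite for large $k$ and \eqref{rate} holds.
\end{corollary}

We now compare these results with earlier work. Chen and Cheng \cite{CC} proved that coercivity of the Mabuchi energy implies existence. Coercivity has been characterized by conditions on the pairs $(R,\Delta)$ which are uniform in $k$ (Paul \cite{P21}, Dervan--Reboulet \cite{DR}), by strengthened forms of K-stability (Boucksom--Jonsson, see \cite{BJ}, and Darvas--Zhang \cite{DZ}), and by uniform K-stability (Trusiani \cite{Tr}). Theorem C is of a different kind. It keeps ordinary K-polystability, which is only applied to test configurations with smooth central fiber, and its proof does not use the estimates of Chen and Cheng. Theorem B also detects smoothness of the limit in the strictly semistable case, where coercivity fails. We stress that \eqref{rate} is a condition on a sequence of real numbers, not an algebraic one, and that we have not computed $C(n)$.

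The approximation of cscK metrics by finite dimensional minimizers goes back to Donaldson's balanced metrics \cite{D01}. Faster algebraic approximations were proposed in \cite{D09}, and exponential convergence was observed numerically by Headrick and Nassar \cite{HN}. Part (1) of Theorem B is the easier half of our results. It combines a construction familiar from analytic Toeplitz theory \cite{Cha,De} with the argument by which Chen \cite{Ch4} and Tosatti \cite{To} bound the Mabuchi energy from below.

The proof of Theorem A has two steps. In Section 2 we use the positivity of the Gauss map to show that an almost minimizing Bergman metric has geometry bounded by a power of $d$. The implicit function theorem does not apply to such a metric, because the Lichnerowicz operator may have arbitrarily small eigenvalues. Indeed, the cscK metric may be infinitely far away in $\HH_\om$. In Sections 3 and 4 we add to $\nu_\om$ a small multiple $\eta q$ of a Riemannian functional which controls the geometry. Diffeomorphism invariance implies that $\nu_\om+\eta q$ is still convex where $q$ is under control, and this allows us to let $\eta\to0$ uniformly in time along the gradient flow. The underlying contraction property of convex gradient flows was used for the Calabi flow by Calabi and Chen \cite{CaCh}. The proofs are completed in Section 5.

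\subsection{Notations and Preliminaries}

We write $\om=\sqrt{-1}\,g_{i\bar j}dz^i\wedge d\bar z^j$, $\om_\vp=\om+\ddb\vp$ and $dV=\om_\vp^n/n!$. The scalar curvature is $S=g^{i\bar j}R_{i\bar j}$, and $\mu$ is its average. The Mabuchi energy is determined by $\nu_\om(0)=0$ and
\[
d\nu_\om(u)=-\int_Xu\,(S-\mu)\,dV .
\]
It satisfies the cocycle rule $\nu_\om(\vp+u)=\nu_\om(\vp)+\nu_{\om_\vp}(u)$, the scaling rule $\nu_{k\om}(k\vp)=k^n\nu_\om(\vp)$, and the Chen--Tian formula
\begin{equation}\label{chentian}
\begin{split}
n!\,\nu_\om(u)={}&\int_X\log\frac{\om_u^n}{\om^n}\,\om_u^n-\sum_{i=0}^{n-1}\int_Xu\Ric(\om)\wedge\om^i\wedge\om_u^{n-1-i}\\
&+\frac{\mu}{n+1}\sum_{i=0}^n\int_Xu\,\om^i\wedge\om_u^{n-i}.
\end{split}
\end{equation}

We give $\HH_\om$ the Mabuchi metric $\int_Xuv\,dV$ \cite{M}. Its torsion free metric connection is $D_tu=\dot u-\mathrm{Re}\,(g^{i\bar j}\dot\vp_iu_{\bar j})$, and $\grad$ and $\Hess$ refer to this structure. Thus
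\[
\Hess F(u,u)=\frac{d^2}{dt^2}\Big|_{t=0}F\Big(\vp+tu+\tfrac{t^2}{2}|\partial u|^2\Big).
\]
Writing $\DD u=(u_{;\bar i\bar j})$, one has
\begin{equation}\label{hessnu}
\Hess\nu_\om(u,u)=\int_X|\DD u|^2dV .
\end{equation}

For a tensor $T$ let $\|T\|_j^2=\sum_{i\leq j}\int|\nabla^iT|^2dV$, and let $H^j$ be the corresponding Sobolev space. We use Hamilton's inequalities \cite[\S12]{H}: for $0<i\le j$,
\begin{equation}\label{hamilton}
\begin{split}
\|\nabla^iT\|_0&\leq C\|T\|_0^{1-i/j}\|\nabla^jT\|_0^{i/j},\\
\|\nabla^iT\|_{L^{2j/i}}&\leq C\|T\|_{L^\infty}^{1-i/j}\|\nabla^jT\|_0^{i/j},
\end{split}
\end{equation}
with $C$ independent of the metric.

In Sections 2--4, the letters $c$ and $C$ denote positive constants depending only on $n$ and on the number of derivatives involved, and
\[
A\lesssim B\quad\text{means}\quad A\leq\Lambda^CB .
\]

We quote two theorems. The first is established in the proof of \cite[Theorem 2]{Sz}; see also \cite{To,CS}.

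\begin{theorem}[Sz\'ekelyhidi]\label{deform}
Let $(M,J_0,\om)$ be a compact cscK manifold, with $\om$ the curvature of a fixed Hermitian line bundle with connection. If $J$ is an integrable complex structure compatible with $\om$ and sufficiently close to $J_0$ in $C^\infty$, then the polarized manifold defined by $J$ has a smooth cscK degeneration.
\end{theorem}

\begin{theorem}[Chen \cite{Ch3}]\label{chen}
For $\vp,\psi\in\HH_\om$, with $\mathrm{dist}$ the Mabuchi distance,
\[
\nu_\om(\psi)\geq\nu_\om(\vp)-\mathrm{dist}(\vp,\psi)\,\|S(\om_\vp)-\mu\|_{L^2(\om_\vp)} .
\]
\end{theorem}

\section{The Gauss Map of an Almost Minimizing Embedding}

In this section $X^n\subset\PP^N$ is smooth of degree $d\geq2$, and $\om$ is the restriction of $\om_{FS}=\ddb\log|z|^2$. No constant depends on $N$.

\begin{proposition}\label{gauss}
For every $\ell$ there is $C_1=C_1(n,\ell)$ such that, if $\nu_\om\geq-d^{-C_1}$ on $\HH_\om$, then $\om$ is $(d^{C_1},\ell)$-bounded.
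\end{proposition}

Let $\II$ be the second fundamental form of $X$ and put $m:=\max(1,\sup|\II|)$.

\begin{lemma}\label{graph}
The injectivity radius of $X$ is at least $c/m$. Moreover $|\nabla^j\II|\leq Cm^{j+1}$ and $|\nabla^j\Rm|\leq Cm^{j+2}$ for all $j$.
\end{lemma}

\begin{proof}
Take the standard affine chart centered at $x\in X$. In its unit ball the Euclidean second fundamental form of $X$ is at most $Cm$, so the tangent planes turn at a rate at most $Cm$. Hence a neighborhood of $x$ in $X$ is the graph, over the ball of radius $c/m$ in $T_xX$, of a holomorphic map $F$ with $F(0)=0$ and $|dF|\leq1$. The Cauchy estimates for vector valued maps give $|\partial^jF|\leq Cm^{j-1}$ on the ball of half the radius. The induced metric has potential $\log(1+|w|^2+|F(w)|^2)$, and the assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
The volume of $X$ is $(2\pi)^nd/n!$. By Lemma \ref{graph} it suffices to show that $m\leq Cd$.

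The closed form
\[
\beta:=(n+1)\om-\Ric(\om)
\]
is the pull back of the Pl\"ucker form under the Gauss map (compare \cite[\S5]{P12}). By the Gauss equation,
\[
\beta\geq0,\qquad\tr_\om\beta=n(n+1)-S=|\II|^2 .
\]
Let $\gamma$ be the genus of a general curve section of $X$. Adjunction and the bound $2\gamma\leq(d-1)(d-2)$ give
\begin{equation}\label{class}
0\leq d\,\big(n(n+1)-\mu\big)=n(2\gamma-2+2d)\leq nd^2 .
\end{equation}
(This integer is the degree of the hyperdiscriminant.)

Fix $x\in X$. Put $\tau(y)=1-|\langle x,y\rangle|^2/(|x|^2|y|^2)$ and $B_\rho=\{\tau<\rho^2\}\subset\PP^N$. If $T$ is a closed positive current of bidimension $(p,p)$ on $\PP^N$, then
\[
\rho\mapsto\rho^{-2p}\int_{B_\rho}T\wedge\om_{FS}^p
\]
is nondecreasing on $(0,1]$. Indeed, by Stokes' theorem it is Lelong's ratio in the affine chart centered at $x$. Applying this to $[X]$ and to $[X]\wedge\beta$, we find that $\Vol(X\cap B_\rho)\leq Cd\rho^{2n}$ and that
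\[
\Theta_x(\rho):=\rho^{2-2n}\int_{X\cap B_\rho}|\II|^2dV
\]
is nondecreasing.

Let $\eps=d^{-C_1}$ and $0<\delta<1/2$. Choose a cutoff $0\le f\leq1$ which is a function of $\tau/\delta^2$, equals $1$ on $B_\delta$, and vanishes outside $B_{2\delta}$. Then $\pm\ddb f\leq C\delta^{-2}\om_{FS}$ on $\PP^N$. These inequalities restrict to $X$ whatever its curvature may be. So for small $t>0$ the function $u=-t\delta^2f$ lies in $\HH_\om$, with $|u|\leq t$ and $\pm\ddb u\leq Ct\om$.

Insert $u$ in \eqref{chentian}. In the first term use $y\log y\leq(y-1)+(y-1)^2$. In the others use $\Ric(\om)=(n+1)\om-\beta$, the positivity of $\beta$, and \eqref{class}. The result is
\[
-\eps\leq\nu_\om(u)\leq t\delta^2\int_Xf\,(S-\mu)\,dV+Cd^2t^2 .
\]
Take $t=\sqrt\eps$, which is allowed if $C_1$ is large. Since $|\II|^2=(n(n+1)-\mu)-(S-\mu)$, we obtain
\begin{equation}\label{density}
\Theta_x(\delta)\leq Cd^2\big(\delta^2+\sqrt\eps\,\delta^{-2n}\big).
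\end{equation}

Suppose now that $m>1$, and choose $x$ with $|\II|(x)=m$. By Lemma \ref{graph}, $|\II|\geq m/2$ on an intrinsic ball about $x$ of radius $c/m$, whose volume is at least $cm^{-2n}$. Therefore $\Theta_x(1/m)\geq c_0$ for some $c_0=c_0(n)>0$. Choose $\delta=c_1/d$ with $c_1=c_1(n)$ small, and then $C_1$ large, so that the right side of \eqref{density} is less than $c_0$. Monotonicity forces $1/m>\delta$.
\end{proof}

\section{Riemannian Functionals and the Mabuchi Metric}

\subsection{A functional that bounds the geometry}

Fix the integers
\[
a=2n+4,\qquad s=5a .
\]
Let $g$ be a metric on a closed manifold of real dimension $2n$. From now on $\Delta\leq0$ denotes its Laplacian and $R=(1-\Delta)^{-1}$ the resolvent on functions. Let $\Gamma(x)$ be the value at $(x,x)$ of the kernel of $R^a$. Define
\[
q=q_1+q_2,\qquad q_1(g)=\int\Gamma^2\,dV,\qquad q_2(g)=\int\big(|\nabla^s\Rm|^2+|\Rm|^2\big)\,dV .
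\]
These functionals are nonnegative and invariant under diffeomorphisms. The role of $q_1$ is to prevent collapse.

We recall some standard facts about a $(\Lambda,a)$-bounded metric. First, $\|T\|_{C^0}\lesssim\|T\|_{n+1}$ for tensors $T$. Second, by commuting derivatives, the norms $\|f\|_i$ and $\|(1-\Delta)^{i/2}f\|_0$ agree up to a factor $\Lambda^C$ for $|i|\leq a$. Third, an operator $H^{-i}\to H^i$ of norm $\lesssim1$ has a kernel whose derivatives of order at most $i-n-1$ in each variable are continuous and $\lesssim1$. In particular $\|\Gamma\|_{C^{n+3}}\lesssim1$, and so
\begin{equation}\label{qinitial}
q(g)\lesssim1\quad\text{if $g$ is $(\Lambda,s)$-bounded.}
\end{equation}
The converse holds with a loss of derivatives.

\begin{proposition}\label{barrier}
If $q(g)+\Vol(g)\leq\Lambda$, then $g$ is $(\Lambda^C,2a)$-bounded.
\end{proposition}

\begin{proof}
By Cauchy--Schwarz, $|R^{a/2}f(x)|^2\leq\Gamma(x)\|f\|_0^2$. Hence $R^{a/2}:L^2\to L^4$ has norm at most $\Lambda^{1/4}$. Imaginary powers of $R$ are unitary on $L^2$, so Stein's interpolation theorem gives the Sobolev inequality
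\[
\|f\|_{L^p}\lesssim\|f\|_1,\qquad\frac1p=\frac12-\frac1{4a}.
\]
Apply it to powers of $|f|$. In the usual way this yields $W^{1,r}\subset L^{r^*}$ for $2\leq r<4a$ and $1/r^*=1/r-1/(4a)$, and by Moser iteration
\begin{equation}\label{morrey}
\|f\|_{L^\infty}\lesssim\|f\|_{L^{8a}}+\|\nabla f\|_{L^{8a}} .
\end{equation}
The norm of each embedding is bounded by a power of $\Lambda$. Combining them with Kato's inequality and the volume bound, we get $\|T\|_{L^\infty}\lesssim\|T\|_{2a+1}$ for all tensors. By \eqref{hamilton}, $\|\Rm\|_s\lesssim1$. Thus $|\nabla^j\Rm|\lesssim1$ for $j\leq2a$.

Next apply \eqref{morrey} to $f=\max(\rho-\mathrm{dist}(x,\cdot),0)$ with $\rho\leq1$. It gives $\rho^{8a}\lesssim\Vol B(x,\rho)$. Taking $\rho=\Lambda^{-C}$ below the curvature scale, the estimate of Cheeger, Gromov and Taylor \cite[Theorem 4.3]{CGT} bounds the injectivity radius from below by a power of $\Lambda^{-1}$.
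\end{proof}

We write $D$ for derivatives in the linear space of symmetric $2$-tensors.

\begin{proposition}\label{nonlocal}
There is a symmetric tensor $E(g)$ with $Dq_1(h)=\int\langle E,h\rangle\,dV$. For every $j\geq0$, the map $g\mapsto E(g)$ is smooth from $C^{a+1+j}$ to $C^j$. If $q(g)+\Vol(g)\leq\Lambda$, then
\[
|D^2q_1(h,h)|\lesssim\|h\|^2_{C^{a+1}},\qquad\|E\|_{C^j}\leq\big(\Lambda+\|\Rm\|_{j+2a}\big)^{C}.
\]
\end{proposition}

\begin{proof}
For a fixed function $w$ we have $\int w\Gamma\,dV=\Tr(wR^a)$. The variation of $R$ is $R\Delta'R$, where
\[
\Delta'f=-\langle h,\nabla^2f\rangle-\langle\operatorname{div}h-\tfrac12d\tr h,\,df\rangle .
\]
Therefore
\[
Dq_1(h)=2\sum_{b=1}^{a}\Tr\big(\Delta'\,R^{a+1-b}\,\Gamma R^b\big)-\frac12\int\Gamma^2\tr h\;dV .
\]
One of the exponents $b$ and $a+1-b$ is at least $n+3$, and multiplication by $\Gamma\in C^{n+3}$ is bounded on $H^{\pm(n+3)}$. So $R^{a+1-b}\Gamma R^b$ maps $H^{-n-3}$ to $H^{n+3}$, and its kernel is $C^2$. Write each trace as an integral over the diagonal and integrate the terms containing $\nabla h$ by parts. This produces $E$ as a combination of $\Gamma^2g$ and of derivatives of order at most two of these kernels along the diagonal.

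Assume $q(g)+\Vol(g)\leq\Lambda$, and let $h$ be a complex symmetric tensor with $\|h\|_{C^{a+1}}<\Lambda^{-C}$. For $-a\leq i\leq a-2$ the operator $1-\Delta_{g+h}:H^{i+2}\to H^i$ depends holomorphically on $h$. By Proposition \ref{barrier} and a Neumann series, it has an inverse of norm $\lesssim1$. The formulas for $q_1(g+h)\in\CC$ and $E(g+h)\in C^0$ therefore define holomorphic maps of size $\lesssim1$ on this ball. The Cauchy estimates give the bound on $D^2q_1$, as well as
\[
\|D^iE(h_1,\dots,h_i)\|_{C^0}\lesssim\|h_1\|_{C^{a+1}}\cdots\|h_i\|_{C^{a+1}} .
\]

To gain derivatives we use invariance, as in \cite{EM}. Differentiating $E(f^*g)=f^*E(g)$ gives $L_YE=DE(L_Yg)$ for every vector field $Y$. Inductively, $L_{Y_1}\cdots L_{Y_j}E$ is a sum of terms $D^iE(h_1,\dots,h_i)$, in which each argument is an iterated Lie derivative of $g$ of order at most $j$. This proves the smoothness assertion. Now take the $Y$'s to be cutoffs of normal coordinate fields. We obtain a bound on $\|E\|_{C^j}$ which is polynomial in $\Lambda$ and $\|\Rm\|_{C^{j+a+3}}$, and the latter norm is $\lesssim\|\Rm\|_{j+2a}$.
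\end{proof}

\subsection{The Hessian of an invariant functional}

We regard $q$ as a function on $\HH_\om$. The next lemma says that its first two derivatives in a direction $u$ depend only on $\DD u$. It is the infinitesimal form of the observation of Semmes \cite{Se} and Donaldson \cite{D99} that geodesics are Hamiltonian flows in imaginary time.

Fix a point of $\HH_\om$, and call its K\"ahler form $\om$ and its metric $g=\om(\cdot,J\cdot)$. For a real function $u$ put
\[
Z=g^{i\bar j}u_{\bar j}\,\partial_i,\qquad\xi=\tfrac12(Z+\bar Z),\qquad A=L_\xi J,
\]
\[
h=-\om(\cdot,A\,\cdot),\qquad\tilde h=\om(\cdot,JA\,\cdot).
\]
The real symmetric tensors $h$ and $\tilde h$ have no $(1,1)$ part, and
\begin{equation}\label{components}
h_{\bar i\bar j}=-u_{;\bar i\bar j},\qquad\tilde h_{\bar i\bar j}=\pm\sqrt{-1}\,u_{;\bar i\bar j}.
\end{equation}

\begin{lemma}\label{levi}
We have $dq(u)=Dq(h)$ and
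\[
\Hess q(u,u)=D^2q(h,h)+D^2q(\tilde h,\tilde h)+2Dq\big(g(\cdot,A^2\cdot)\big).
\]
\end{lemma}

\begin{proof}
Let $\vp_t=tu+\frac{t^2}2|\partial u|^2$, and let $\xi_t$ be the vector field associated with $\dot\vp_t$ and $\om_{\vp_t}$. Then $L_{\xi_t}\om_{\vp_t}=\ddb\dot\vp_t$, so the flow $f_t$ of $-\xi_t$ satisfies $f_t^*\om_{\vp_t}=\om$. For $J_t=f_t^*J$ we have, at $t=0$,
\[
\dot J=-A,\qquad\ddot J=L_\xi A-L_{\dot\xi}J .
\]
The $(1,0)$ part of $\dot\xi$ is
\[
\tfrac12\big(-Z^i_{\ ;k}Z^k+g^{i\bar j}(|\partial u|^2)_{\bar j}\big)\partial_i=\tfrac12\bar Z(Z^i)\,\partial_i ,
\]
which says that $\dot\xi=J[J\xi,\xi]$.

Let $I_t$ be the pull back of $J$ by the flow of the Hamiltonian field $J\xi$. Integrability gives $L_{JY}J=JL_YJ$ for all $Y$. So $\dot I=JA$ at $t=0$, and
\begin{align*}
\ddot I=L_{J\xi}(JA)&=JA^2+J\big(L_\xi(JA)+L_{[J\xi,\xi]}J\big)\\
&=2JA^2-L_\xi A+L_{\dot\xi}J .
\end{align*}
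Thus $\ddot J+\ddot I=2JA^2$. By invariance, $q(\om(\cdot,J_t\cdot))=q(\vp_t)$, while $q(\om(\cdot,I_t\cdot))$ is constant. Differentiating the first identity once gives $dq(u)=Dq(h)$. Adding the second derivatives of the two functions gives the formula for the Hessian.
\end{proof}

We write $P^w_e$ for any universal linear combination of contractions
\[
\nabla^{i_1}\Rm*\dots*\nabla^{i_r}\Rm\qquad\text{with}\quad r\geq e,\quad\sum_\alpha(i_\alpha+2)=w .
\]

\begin{proposition}\label{convex}
Suppose that $q+\Vol+\|\Rm\|_{2s+2}\leq\Lambda$ at a point of $\HH_\om$. Then at that point, for all $u$,
\[
|dq(u)|^2\leq\Lambda^C\|\DD u\|_0^2,\qquad\Hess q(u,u)\geq-\Lambda^C\|\DD u\|_0^2 .
\]
\end{proposition}

\begin{proof}
The Riemannian gradient of $q_2$ has the form $P_1^{2s+4}+P_1^4$. By \eqref{hamilton} and Proposition \ref{barrier} its $L^2$ norm is $\lesssim1$. The same holds for $E$. The first inequality now follows from Lemma \ref{levi} and \eqref{components}.

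For the second, note that $|\nabla^j\Rm|\lesssim1$ for $j\leq s$. Call a quantity \emph{negligible} if its absolute value is $\lesssim\|\DD u\|_{s+1}\|\DD u\|_{s+2}$. In Lemma \ref{levi}, the term $Dq(g(\cdot,A^2\cdot))$ is negligible. So are the terms coming from $q_1$, by Proposition \ref{nonlocal}.

Up to an overall sign, the linearized curvature tensor is $\mathcal Ah+\Rm*h$, where
\[
2(\mathcal Ah)_{\alpha\beta\gamma\delta}=\nabla_\alpha\nabla_\gamma h_{\beta\delta}+\nabla_\beta\nabla_\delta h_{\alpha\gamma}-\nabla_\alpha\nabla_\delta h_{\beta\gamma}-\nabla_\beta\nabla_\gamma h_{\alpha\delta}.
\]
Hence $D^2q_2(h,h)-2\|\nabla^s\mathcal Ah\|_0^2$ is a sum of integrals of terms $\nabla^ih*\nabla^jh$, with $i,j\leq s+2$ and $i+j\leq2s+2$, whose coefficients involve at most $s$ derivatives of $\Rm$. These integrals are negligible, and the same is true for $\tilde h$.

By \eqref{components}, the $(i,\bar j,k,\bar l)$ components of $2\mathcal Ah$ and $2\mathcal A\tilde h$ are
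\[
\nabla_i\nabla_kh_{\bar j\bar l}+\nabla_{\bar j}\nabla_{\bar l}h_{ik}\qquad\text{and}\qquad\pm\sqrt{-1}\big(\nabla_i\nabla_kh_{\bar j\bar l}-\nabla_{\bar j}\nabla_{\bar l}h_{ik}\big).
\]
The parallelogram law gives
\[
\|\nabla^s\mathcal Ah\|_0^2+\|\nabla^s\mathcal A\tilde h\|_0^2\geq c\,\|\nabla^s\nabla^{1,0}\nabla^{1,0}\DD u\|_0^2 .
\]
On a K\"ahler manifold, $\|\nabla T\|_0^2=2\|\nabla^{1,0}T\|_0^2+\int\Rm*T*\bar T$ for every tensor $T$. Using this twice and commuting derivatives, we see that the right side is at least $c\|\DD u\|_{s+2}^2$, up to negligible terms. Altogether
\[
\Hess q(u,u)\geq c\|\DD u\|_{s+2}^2-\Lambda^C\|\DD u\|_{s+1}\|\DD u\|_{s+2}.
\]
The first inequality of \eqref{hamilton} and Young's inequality finish the proof.
\end{proof}

\section{The Main Lemma}

For $0<\eta\leq1$ put $F_\eta=\nu_\om+\eta q$, and consider its gradient flow
\begin{equation}\label{flow}
\frac{\partial\vp}{\partial t}=-\grad F_\eta=S-\mu-\eta\grad q,\qquad\vp(0)=0 .
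\end{equation}
Under a variation $\dot\vp=\psi$ the curvature changes by
\[
\dot R_{i\bar jk\bar l}=-\psi_{;i\bar jk\bar l}+\Rm*\nabla^2\psi .
\]
Integration by parts and the Bianchi identities therefore put \eqref{flow} in the form
\begin{equation}\label{flow2}
\begin{split}
\frac{\partial\vp}{\partial t}&=\psi_2+\eta\psi_4+\eta\psi_{s+4}-\eta Q-\mu,\\
\psi_p&=c_p(-\Delta)^{p-2}S+P_2^{2p-2},\qquad c_p>0 .
\end{split}
\end{equation}
Here $\psi_2=S$, and $Q=\grad q_1$ is a contraction of $\nabla^2E$.

This is a quasilinear, strictly parabolic scalar equation of order $2s+8$. By Proposition \ref{nonlocal}, the nonlocal term $Q$ is a smooth map from potentials of class $C^{j+a+5}$ to $C^j$, so it has lower order. The usual contraction argument in parabolic H\"older spaces gives a unique smooth solution for a short time, depending smoothly on $\eta>0$ and on the initial data.

\begin{proposition}\label{smoothing}
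Let $0<\eta\leq1$, and let $\vp$ solve \eqref{flow} on $[0,T)$ with $q+\Vol\leq\Lambda$. Then for every $j$,
\[
\sup_{t<T}\|\Rm(t)\|_j\leq\big(\Lambda+\|\Rm(0)\|_j\big)^C,
\]
where $C=C(n,j)$ is independent of $\eta$ and $T$. If $T<\infty$, the solution extends smoothly past $T$.
\end{proposition}

\begin{proof}
The estimate is clear for $j\leq s$, and $|\Rm|\lesssim1$ by Proposition \ref{barrier}. Let $j>s$ and assume the estimate for $j-1$. Enlarging $\Lambda$, we may suppose that $\|\Rm(t)\|_{j-1}\leq\Lambda$ for all $t$. The time derivative of $\|\nabla^j\Rm\|_0^2$ is linear in $\partial\vp/\partial t$, so we treat the terms of \eqref{flow2} one at a time.

The Bianchi identities give $S_{;i\bar jk\bar l}=c\,\Delta^2R_{i\bar jk\bar l}+P_2^6$. Thus $\psi_p$ changes $\Rm$ by $-c(-\Delta)^p\Rm+P_2^{2p+2}$, and its contribution is
\[
-c\,\|\nabla^{j+p}\Rm\|_0^2+\int_XP_3^{2j+2p+4}\,dV .
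\]
A monomial in the last integrand has $r\geq3$ factors and $2i$ derivatives in all, where $i=j+p+2-r\leq j+p-1$. After integrating by parts we may assume that no factor carries more than $i$ derivatives. By H\"older's inequality and \eqref{hamilton}, its integral is then at most $C\|\Rm\|_{L^\infty}^{r-2}\|\nabla^i\Rm\|_0^2$. Interpolating once more, we find that $\psi_p$ contributes at most
\begin{equation}\label{dissipation}
-c\,\|\Rm\|_{j+p}^2+\Lambda^C .
\end{equation}

The contribution of $Q$ is a sum of integrals of
\[
\nabla^j\Rm*\nabla^{j+4}Q\qquad\text{and}\qquad\nabla^j\Rm*\nabla^b\Rm*\nabla^{j+2-b}Q\quad(0\leq b\leq j).
\]
Where necessary, integrate by parts until $Q$ carries at most $j-s$ derivatives. Since $j-s+2+2a\leq j-1$, Proposition \ref{nonlocal} gives $\|Q\|_{C^{j-s}}\lesssim1$. By \eqref{hamilton}, the contribution is therefore
\[
\lesssim\|\Rm\|_{j+s+4}+\|\Rm\|_j^2 .
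\]
In \eqref{flow2}, $Q$ and $\psi_{s+4}$ carry the same factor $\eta$. So this is absorbed by \eqref{dissipation} for $p=s+4$, at the cost of increasing $C$. Keeping only the dissipation which comes from $\psi_2$, we arrive at
\[
\frac{d}{dt}\|\nabla^j\Rm\|_0^2\leq-c\,\|\nabla^j\Rm\|_0^2+\Lambda^C .
\]
This proves the estimate.

Consequently $\partial\vp/\partial t$ and all its covariant derivatives are bounded. If $T<\infty$, the metrics are uniformly equivalent and $\vp(t)$ converges smoothly in $\HH_\om$ as $t\to T$. The flow can then be restarted.
\end{proof}

For fixed $\eta$, monotonicity of $F_\eta$ bounds $q$ along the flow, but the bound blows up as $\eta\to0$. The point of the following lemma is that $q$ stays bounded nevertheless. Note that $2s+2=20n+42$.

\begin{mainlemma}
There is $C'(n)$ with the following property. Let $(X,\om)$ be a $(\Lambda,2s+2)$-bounded K\"ahler manifold with $\nu_\om\geq-\Lambda^{-C'(n)}$ on $\HH_\om$. Then for all sufficiently small $\eta>0$ the flow \eqref{flow} exists for all time and satisfies $q(\vp(t))\leq q(0)+1$.
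\end{mainlemma}

\begin{proof}
Put $q_0=q(0)$. By \eqref{qinitial}, $q_0\lesssim1$. As long as a solution satisfies $q\leq q_0+2$, Proposition \ref{smoothing} gives $\|\Rm\|_{2s+2}\lesssim1$. By Proposition \ref{convex} and \eqref{hessnu}, there is then a number $B$ with $1\le B\lesssim1$, independent of $\eta$ and $t$, such that
\begin{equation}\label{key}
\Hess F_\eta(u,u)\geq\tfrac12\|\DD u\|_0^2\geq B^{-1}\,dq(u)^2\qquad\text{for }0<\eta\leq B^{-1}.
\end{equation}
Let $\eps=\Lambda^{-C'(n)}$ and $\eta_0=\sqrt\eps$. We choose $C'(n)$ so large that
\begin{equation}\label{choice}
(1+2B)\,\eta_0+\big(B(\eps+\eta_0q_0)\big)^{1/2}\leq1 .
\end{equation}
In particular $\eta_0\leq B^{-1}$.

Fix $\eta_1\in(0,\eta_0)$. Suppose that for every $\eta\in[\eta_1,\eta_0]$ the solution $\vp(\eta,t)$ exists on $[0,T]$, and that $q(\eta,t):=q(\vp(\eta,t))\leq q_0+2$ there. We shall show that $q(\eta,T)\leq q_0+1$.

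\smallskip
\emph{Step 1: the largest value of $\eta$.} Since $F_{\eta_0}$ decreases along its flow and $\nu_\om\geq-\eps$, we have $-\eps+\eta_0\,q(\eta_0,t)\leq\eta_0q_0$. That is,
\begin{equation}\label{step1}
q(\eta_0,t)\leq q_0+\eta_0 .
\end{equation}

\emph{Step 2: variation in $\eta$.} Let $u=\partial\vp/\partial\eta$ and $w=dq(u)=\partial q/\partial\eta$. The connection is torsion free, so $D_tu=-D_\eta\grad F_\eta$. By \eqref{key},
\[
\frac12\frac{d}{dt}\|u\|_0^2=-\Hess F_\eta(u,u)-dq(u)\leq-B^{-1}w^2+|w| .
\]
As $u=0$ at $t=0$, integration gives $\int_0^Tw^2dt\leq B\int_0^T|w|\,dt$. By Cauchy--Schwarz, $\int_0^T|w|\,dt\leq BT$. Integrating this in $\eta$ and using \eqref{step1}, we obtain for every $\eta\in[\eta_1,\eta_0]$
\begin{equation}\label{step2}
\frac2T\int_{T/2}^Tq(\eta,t)\,dt\leq q_0+(1+2B)\,\eta_0 .
\end{equation}

\emph{Step 3: variation in $t$.} Let $\psi=\partial\vp/\partial t=-\grad F_\eta$. By \eqref{key},
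\begin{equation}\label{speed}
\frac12\frac{d}{dt}\|\psi\|_0^2=-\Hess F_\eta(\psi,\psi)\leq-B^{-1}\Big(\frac{\partial q}{\partial t}\Big)^2 .
\end{equation}
In particular $\|\psi\|_0$ is nonincreasing. Since $F_\eta\geq-\eps$, it follows that
\[
t\,\|\psi(t)\|_0^2\leq\int_0^t\|\psi\|_0^2\,dt'=F_\eta(0)-F_\eta(\vp(\eta,t))\leq\eps+\eta_0q_0 .
\]
Integrate \eqref{speed} over $[T/2,T]$ and apply Cauchy--Schwarz:
\begin{equation}\label{step3}
\Big(\int_{T/2}^T\Big|\frac{\partial q}{\partial t}\Big|\,dt\Big)^2\leq\frac T2\cdot\frac B2\,\|\psi(T/2)\|_0^2\leq B(\eps+\eta_0q_0).
\end{equation}

The right sides of \eqref{step2} and \eqref{step3} do not depend on $T$. Together with \eqref{choice} they give $q(\eta,T)\leq q_0+1$.

The set of $T$ for which our supposition holds is thus open, by short time existence, continuous dependence and compactness of $[\eta_1,\eta_0]$. It is closed by Proposition \ref{smoothing}, and it contains all small $T$. Hence it contains every $T>0$. Since $\eta_1$ was arbitrary, the lemma follows.
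\end{proof}

\begin{proof}[Proof of Theorem D]
Choose $\eta_i\to0$, and let $\om_i$ be the metric at time $t=i$ on the flow with parameter $\eta_i$. By the Main Lemma and Propositions \ref{barrier} and \ref{smoothing}, these metrics have a common lower bound on the injectivity radius and common bounds on each derivative of the curvature. In particular $\grad q$ is uniformly bounded at the $\om_i$. By Step 3,
\[
\|S(\om_i)-\mu\|_0\leq\Big(\frac{\eps+\eta_0q_0}{i}\Big)^{1/2}+\eta_i\|\grad q\|_0\longrightarrow0 .
\]
The volume is fixed, so the diameters are bounded. By the Cheeger--Gromov compactness theorem, a subsequence of the metrics converges smoothly modulo diffeomorphisms, together with the parallel tensors $J$ and $\om_i$. The limit is K\"ahler, and its scalar curvature is $\mu$.
\end{proof}

\section{Completion of the Proofs}

\subsection{Proof of Theorem A}

Let $C_1=C_1(n,2s+2)$ be given by Proposition \ref{gauss}, and put $C(n)=C_1\max(1,C'(n))$. Choose $\sigma$ with $\nu_\om(\vp_\sigma)<\inf_{\HH_\om}\nu_\om+d^{-C(n)}$, and replace $X$ by $\sigma X$. By the cocycle rule we now have $\nu_\om\geq-d^{-C(n)}$ on $\HH_\om$. Proposition \ref{gauss} shows that Theorem D applies with $\Lambda=d^{C_1}$.

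We obtain metrics $\om_i\in[\om]$ and diffeomorphisms $f_i$ such that $f_i^*(J,\om_i)$ converges smoothly to a cscK structure $(J_\infty,\om_\infty)$. The classes $f_i^*[\om_i]/2\pi$ are integral and convergent, hence eventually constant. By Moser's lemma we may assume that $f_i^*\om_i=\om_\infty$. Theorem \ref{deform} then gives a smooth cscK degeneration $\XX$ of $X$, for a polarization with the same real Chern class as $\mathcal O_X(1)$.

The choice of line bundle within this class is immaterial. Indeed, let $D$ be a divisor of $\mathcal O_X(1)$. The closure of $D\times\CC^*$ in the smooth variety $\XX$ is an invariant Cartier divisor, and so defines an equivariant extension $\LL$ of $\mathcal O_X(1)$. Since $\XX\to\CC$ is differentiably trivial, $2\pi c_1(\LL|_{X_0})$ is the given cscK class. In particular $\LL$ is relatively ample. \qed

\subsection{Exponential approximation}

\begin{lemma}\label{analytic}
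Let $(Y,L)$ be a polarized manifold of dimension $n$, and let $h$ be a real analytic metric on $L$ with positive curvature. There is $c>0$ such that, for all large $k$, some basis $\{s_i\}$ of $H^0(Y,L^k)$ satisfies
\[
\Big\|\sum_i|s_i|^2_{h^k}-1\Big\|_{C^2}\leq e^{-ck}.
\]
\end{lemma}

\begin{proof}
Polarizing the local potentials of $h$ gives a holomorphic section $\Psi$ of $L\boxtimes\bar L$ near the diagonal of $Y\times\bar Y$. It equals $1$ on the diagonal, in the trivialization given by $h$, and it satisfies $|\Psi(x,y)|\leq e^{-c\,\mathrm{dist}(x,y)^2}$. Let $\chi$ be a symmetric cutoff supported in this neighborhood and equal to $1$ near the diagonal. Then $\overline\partial(\chi\Psi^k)=O(e^{-ck})$.

By H\"ormander's estimate, for large $k$ there is a holomorphic section $K_k$ of $(L\boxtimes\bar L)^k$ with
\[
\|K_k-\chi\Psi^k\|_{L^2}=O(e^{-ck}).
\]
Replacing $K_k$ by its Hermitian part, we may regard it as the kernel of a self-adjoint operator on $H^0(Y,L^k)$. The difference $K_k-\Psi^k$ is holomorphic near the diagonal. The Cauchy estimates on balls of radius $1/k$ give $\|K_k(x,x)-1\|_{C^2}\leq e^{-ck}$, with a smaller $c$.

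It remains to show that the operator is positive definite, for then $K_k=\sum s_i\otimes\bar s_i$ for some basis. The off-diagonal expansion of the Bergman kernel $\Pi_k$ (see \cite{BBS,MM}) gives, uniformly on $Y\times Y$,
\[
\big|\Pi_k-(k/2\pi)^n\chi\Psi^k\big|\leq Ck^{n-1}\chi|\Psi|^k+Ck^{-1}.
\]
Also $\int\chi|\Psi(x,\cdot)|^k\,dV\leq Ck^{-n}$. By Schur's test, the operator with kernel $(k/2\pi)^nK_k$ differs from the identity of $H^0(Y,L^k)$ by $O(1/k)$ in norm.
\end{proof}

\subsection{Proof of Theorem B}

When $\nu_\infty$ is finite, the scaling and cocycle rules show that the $k$th embedding has
\begin{equation}\label{gapk}
d=k^n(L^n),\qquad\gap=k^n(\nu_k-\nu_\infty).
\end{equation}
So part (2) is a restatement of Theorem A.

For part (1), let $(\XX,\LL)$ be a smooth cscK degeneration, with fibers $X_z$. As in the proof of Theorem A, we may assume that $\LL|_{X_1}=L$. Choose a smooth metric $H$ on $\LL$ whose curvature on $X_0$ is the cscK form $\om_0$. Its curvature $\om_z$ on $X_z$ is positive for small $z$. The action gives isomorphisms $\alpha_t:(X,L)\to(X_{e^{-t}},\LL)$, and for large $t$ we write $\alpha_t^*H=he^{-\vp_t}$ with $\vp_t\in\HH_\om$.

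The function $\dot\vp_t$ is the pull back of a smooth function on $\XX$, so it is bounded. The fiberwise scalar curvature is smooth near $X_0$ and equals $\mu$ on $X_0$, so $S(\om_{\vp_t})-\mu=O(e^{-t})$. It follows that $\nu_\om(\vp_t)$ has a finite limit, and that $\mathrm{dist}(\vp_t,\psi)=O(t)$ for each fixed $\psi\in\HH_\om$. Theorem \ref{chen} gives $\nu_\om(\psi)\geq\nu_\om(\vp_t)-O(te^{-t})$. Hence
\begin{equation}\label{limit}
\nu_\infty=\lim_{t\to\infty}\nu_\om(\vp_t)>-\infty .
\end{equation}

By elliptic regularity $H|_{X_0}$ is real analytic. For large $k$ take the basis $\{s_i\}$ of Lemma \ref{analytic} on $X_0$. By Serre vanishing it extends to sections of $\LL^k$ which form a basis on each nearby fiber. The function
\[
w_k=\tfrac1k\log\sum_i|s_i|^2_{H^k}
\]
is smooth near $X_0$, and for large $t$ the sum $\vp_t+\alpha_t^*w_k$ is a Bergman potential of level $k$ on $X$. By the cocycle rule,
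\[
\nu_k\leq\nu_\om(\vp_t)+\nu_{\om_z}(w_k|_{X_z}),\qquad z=e^{-t}.
\]
Let $t\to\infty$ with $k$ fixed. By \eqref{limit} and \eqref{chentian},
\[
\nu_k\leq\nu_\infty+\nu_{\om_0}(w_k|_{X_0})\leq\nu_\infty+Ce^{-ck},
\]
where $C$ does not depend on $k$. Decreasing $c$ gives the assertion. \qed

\subsection{Proof of Theorem C}

A cscK manifold is K-polystable \cite{BDL}. So (1) implies (2), by Theorem B applied to the trivial configuration. Clearly (2) implies (3).

Assume (3). Since $\nu_k\to\nu_\infty$, summing \eqref{rate} shows that $\nu_\infty$ is finite and that $\nu_k-\nu_\infty=O(k^{1-p(n)})$. By \eqref{gapk}, the gap of the $k$th embedding is $O(k^{-nC(n)-1})$. This is less than $d^{-C(n)}$ for large $k$, which is (4).

Assume (4). Theorem A gives a smooth cscK degeneration for a power of $L$. Its Donaldson--Futaki invariant is a multiple of the classical Futaki invariant of the central fiber \cite{D02}, which vanishes. By K-polystability the configuration is a product. Hence $X\cong X_0$ as polarized manifolds, and (1) holds. \qed

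\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{polytope}]
If $X$ is cscK with finite automorphism group, then the Mabuchi energy is proper on $\HH_\om$ \cite{BDL}, and \eqref{rate} holds by Theorem C.

Conversely, \eqref{rate} yields a smooth cscK degeneration $(\XX,\LL)$, as in the proof of Theorem C. For large divisible $k$ it is induced by a one parameter subgroup $\lambda$. The associated Fubini--Study metric on $\LL$ is smooth and fiberwise positive. By \eqref{limit} and the cocycle rule, the Mabuchi energy is bounded along $\lambda$. But Aubin's functional $J$ tends to infinity along every nontrivial normal test configuration \cite{BHJ1,BHJ2}. Properness along $\lambda$ therefore forces $\XX$ to be trivial, and $X$ is cscK.

The same argument, applied to product configurations, shows that the automorphism group contains no copy of $\CC^*$. It is reductive by the Matsushima--Lichnerowicz theorem, and hence finite.
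\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
By Theorem B and the summation above, the stated condition on $\nu_k$ holds exactly when $(X,-K_X)$ has a smooth cscK degeneration. The central fiber of such a degeneration is K\"ahler--Einstein. It is therefore the K-polystable degeneration of $X$, which is unique \cite{LWX}. Conversely, a smooth K-polystable Fano variety is K\"ahler--Einstein \cite{CDS,T15}.
\end{proof}

\end{document}
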